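\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\m}{\mathfrak m}
\newcommand{\IO}{I\Omega}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Gr}{Gr}

\title{Purity, parity and hard Lefschetz for symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the local intersection cohomology of an arbitrary symplectic singularity vanishes in odd degrees and is pure of type $(p,p)$ in degree $2p$. The proof is an induction on dimension, which establishes at the same time a hard Lefschetz theorem for the symplectic form on the intersection de Rham complex. It follows that links of symplectic singularities have mixed Tate cohomology, and that the Looijenga--Lunts--Verbitsky theorem holds for the intersection cohomology of every primitive symplectic variety.
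\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a symplectic variety of dimension $2n$, that is, a normal complex space with rational singularities, together with a holomorphic symplectic form $\sigma$ on $X_\reg$. The form extends to every resolution of $X$, and this definition agrees with that of Beauville \cite{Be, Na, KS}.

Suppose that $X$ has a resolution on which $\sigma$ remains symplectic. Kaledin proved that the fibres of this resolution have no odd cohomology, and that their even cohomology consists of Hodge classes \cite{Ka}. By the decomposition theorem, the stalks of the intersection complex $IC_X$ have the same two properties. Many symplectic varieties have no such resolution; a singular, $\Q$-factorial, terminal one never does. The problem is to decide whether purity and parity are properties of all symplectic singularities.

We prove that they are, and we also settle the global counterpart of the problem. On a compact symplectic manifold, the powers of $\sigma$ give isomorphisms $H^{n-k,q}\simeq H^{n+k,q}$. If the manifold is irreducible, its cohomology carries an action of $\so(4,b_2-2)$ \cite{LL, Ve}. We extend both statements to intersection cohomology, with no restriction on the singularities.

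The local and the global statements come from one vanishing theorem for the graded pieces of the de Rham complex of $IC_X$ (Theorem \ref{step} and Corollary \ref{van}). The vanishing on a punctured neighbourhood of a point implies that $\sigma$ satisfies hard Lefschetz there. Hard Lefschetz on the punctured neighbourhood then forces the vanishing at the point.

\subsubsection{Earlier results}
Besides Kaledin's theorem, parity of $IC_X$ is known for quotient singularities, where it is trivial, and for several families treated by their own methods. These include nilpotent orbit closures \cite{Lu} and hypertoric varieties \cite{PW}.

On the global side, the closest work is that of Tighe \cite{Ti}. He proved symplectic hard Lefschetz and the Looijenga--Lunts--Verbitsky theorem in intersection cohomology for primitive symplectic varieties with \emph{isolated} singularities. We know of no earlier proof of the local or the global statements for arbitrary singularities.

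Several ideas used below come from elsewhere. Transporting a vanishing theorem of Nakano type by a power of $\sigma$ is Kaledin's method in the smooth case. The use of the de Rham differential to obtain a vanishing in a borderline degree goes back to the study of isolated singularities \cite{vSS}. Our support condition is the one that defines coherent intermediate extensions in \cite{AB}. The passage from symplectic hard Lefschetz to the Lie algebra by a density argument follows \cite{Ve, Ti}.

\subsubsection{Hodge theory}
We work with Saito's Hodge modules \cite{S1, S2}. The four properties needed for the vanishing theorem are stated in \ref{hodge}. No metric and no $\C^*$-action is used in its proof.

\subsubsection{Plan}
The remainder of the introduction contains the statements. Section 2 proves the vanishing, hard Lefschetz and purity theorems. It relies on a reduction to an isolated point, which is carried out in Section 3. Section 4 treats links, and Section 5 treats compact varieties.

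\subsection{Statements}

We normalize $IC_X$ so that it restricts to $\Q$ in degree $0$ on $X_\reg$. A symplectic variety is Cohen--Macaulay and $\sigma^n$ trivializes its canonical sheaf, so it is Gorenstein. We write $D=R\HH om_{\OO_X}(-,\omega_X)$.

\subsubsection{The intersection de Rham complex}\label{hodge}
Let $(\IO^\bullet_X,F)$ be the analytic filtered de Rham complex of the intersection Hodge module of $X$. We shift it so that it is quasi-isomorphic to $IC_X\otimes\C$, and index $F$ so that it is the filtration by degree of forms on $X_\reg$. Put
\[
\IO^p_X=\Gr^p_F\IO^\bullet_X\,[p]\ \in D^b_{\mathrm{coh}}(X).
\]
This complex restricts to $\Omega^p$ on $X_\reg$. We use the following results of Saito \cite{S1, S2}; see \cite[\S4, \S8]{KS} for an account adapted to complex spaces.

\smallskip
\noindent (H1) $\HH^q(\IO^p_X)=0$ for $p+q>2n$. Indeed, in a local embedding $\IO_X^\bullet$ has no terms in degrees greater than $2n$.

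\smallskip
\noindent (H2) $D(\IO^p_X)\simeq \IO^{2n-p}_X$.

\smallskip
\noindent (H3) Let $\pi:Y\to X$ be a projective resolution. There are morphisms
\[
IC_X\xrightarrow{\ \iota\ }R\pi_*\Q_Y\xrightarrow{\ \rho\ }IC_X,\qquad \rho\circ\iota=\mathrm{id},
\]
which equal the identity where $\pi$ is an isomorphism. Their complexifications underlie filtered morphisms between $\IO^\bullet_X$ and $R\pi_*\Omega^\bullet_Y$. In particular $\IO^p_X$ is a direct summand of $R\pi_*\Omega^p_Y$, and it vanishes unless $0\le p\le 2n$.

\smallskip
\noindent (H4) If $T$ is smooth, then $\IO^p_{T\times S}\simeq\bigoplus_j\Omega^j_T\boxtimes\IO^{p-j}_S$.

\subsubsection{The inductive step}
Consider the following conditions on a symplectic variety, required for all $p$:
\begin{align}
\HH^q(\IO^p_X)&=0 &&\text{for } q>p,\label{A}\\
\codim\Supp\HH^q(\IO^p_X)&\ge 2q+2 &&\text{for } q>0.\label{B}
\end{align}

\begin{thm}[Inductive step]\label{step}
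Let $X$ be a symplectic variety of dimension $2n>0$ and let $x\in X$. Suppose that \eqref{B} holds on $X-\{x\}$. Then $\HH^q(\IO^p_X)_x=0$ whenever $q>p$ or $q\ge n$.
\end{thm}

\begin{cor}\label{van}
Let $X$ be any symplectic variety of dimension $2n$.

i) Vanishing: the conditions \eqref{A} and \eqref{B} hold on $X$.

ii) Hard Lefschetz: for $0\le k\le n$, the wedge product with $\sigma^k$ on $X_\reg$ extends to a morphism
\[
L_k:\IO^{n-k}_X\longrightarrow\IO^{n+k}_X
\]
in $D^b_{\mathrm{coh}}(X)$, and every such extension is an isomorphism.
\end{cor}

\subsection{Local purity and parity}

Let $x\in X$. Over a neighbourhood of $x$, choose a projective resolution $\pi$ such that the reduced fibre $E=\pi^{-1}(x)$ is a simple normal crossing divisor. By (H3), the stalk $\HH^k(IC_X)_x$ is a subspace of $H^k(E,\Q)$. When $X$ is algebraic, this inclusion is a morphism of mixed Hodge structures for Saito's structure on the stalk.

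\begin{thm}[Purity and parity]\label{pure}
Let $x$ be a point of a symplectic variety $X$. Then $\HH^k(IC_X)_x=0$ for $k$ odd. For $k=2p$, the stalk is a mixed Hodge substructure of $H^{2p}(E,\Q)$ isomorphic to a direct sum of copies of $\Q(-p)$.
\end{thm}

\subsubsection{Mixed Hodge structure on the link}
A mixed Hodge structure is \emph{mixed Tate} if its weight graded pieces are direct sums of Tate structures $\Q(j)$. The theorem has the following consequence for ordinary cohomology.

\begin{cor}\label{link}
Let $X$ be an algebraic symplectic variety.

i) The rational cohomology of the link of $X$ at any point is mixed Tate.

ii) Suppose that $X$ is conical, that is, it has a $\C^*$-action which contracts it to a point and rescales $\sigma$. Then the rational cohomology of every symplectic leaf of $X$ is mixed Tate.
\end{cor}

\subsection{The Looijenga--Lunts--Verbitsky algebra}

A compact connected K\"ahler symplectic variety is \emph{primitive} if $H^1(X,\OO_X)=0$ and $H^0(X_\reg,\Omega^2)=\C\sigma$. In that case $V=H^2(X,\Q)$ carries the Beauville--Bogomolov--Fujiki form $(\ ,\ )$, of signature $(3,b_2-3)$ \cite{BL}.

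Let $e_a$ denote the cup product with $a\in V$ on $IH^*(X,\Q)$, and let $h$ be the multiplication by $k-2n$ on $IH^k$. Let $\mathfrak g(X)$ be the Lie algebra generated by all $\mathfrak{sl}_2$-triples of the form $(e_a,h,\Lambda_a)$.

\begin{thm}\label{llv}
Let $X$ be a compact K\"ahler symplectic variety of dimension $2n>0$.

i) The morphism $L_k$ induces isomorphisms $IH^{n-k,q}(X)\simeq IH^{n+k,q}(X)$ for all $k$ and $q$.

ii) If $X$ is primitive, then $\mathfrak g(X)\simeq\so(V\oplus U)$, where $U$ is the hyperbolic plane. In particular $\mathfrak g(X)\otimes\R\simeq\so(4,b_2-2)$.

iii) If $X$ is primitive and $k$ is odd, then $\dim IH^k(X,\Q)$ is divisible by $4$.
\end{thm}

\section{Proof of the vanishing and purity theorems}

\subsection{Hard Lefschetz}\label{HL}

Let $\pi:Y\to X$ be a projective resolution which is an isomorphism over $X_\reg$, and let $\tilde\sigma$ be the extension of $\sigma$ to $Y$. The composite
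\begin{equation}\label{Lk}
\IO^{n-k}_X\xrightarrow{\ \iota\ }R\pi_*\Omega^{n-k}_Y\xrightarrow{\ \tilde\sigma^k\wedge\ }R\pi_*\Omega^{n+k}_Y\xrightarrow{\ \rho\ }\IO^{n+k}_X
\end{equation}
extends the wedge product with $\sigma^k$. This gives the existence of $L_k$. Since $\sigma$ is nondegenerate, $L_k$ is an isomorphism on $X_\reg$.

\begin{lem}\label{rigid}
Suppose that \eqref{B} holds on $X$. Then any morphism $u:\IO^p_X\to\IO^{p'}_X$ which is an isomorphism on $X_\reg$ is an isomorphism.
\end{lem}

\begin{proof}
Let $K$ be the cone of $u$. We claim that
\begin{equation}\label{cone}
\codim\Supp\HH^q(K)\ge 2q+2\qquad\text{for all } q\in\Z .
\end{equation}
For $q>0$ this follows from \eqref{B} and the exact sequence
\[
\HH^q(\IO_X^{p'})\to\HH^q(K)\to\HH^{q+1}(\IO_X^p).
\]
For $q\le0$ it holds because $K$ is supported on the singular locus, which has codimension at least $2$.

The complex $K'=(DK)[1]$ is the cone of $Du$. By (H2), $Du$ is a morphism of the same kind as $u$, so $K'$ also satisfies \eqref{cone}.

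Assume that $K_y\neq0$ at some point $y$. Let $\mathfrak p\subset\OO_{X,y}$ be a minimal prime of the support of $K_y$, and let $c$ be its height. Choose $q$ with $H^q(K_{\mathfrak p})\ne0$. By \eqref{cone} we have $c\ge2q+2$.

The cohomology of $K_{\mathfrak p}$ has finite length over a Gorenstein local ring of dimension $c$. Hence $H^{c-q-1}(K'_{\mathfrak p})$ is the Matlis dual of $H^q(K_{\mathfrak p})$, and it is nonzero. Now \eqref{cone} for $K'$ gives $c\ge 2(c-q)$, that is, $c\le 2q$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{step}}

Let $(R,\m)$ be the local ring $\OO_{X,x}$, and put
\[
A^{p,q}=\HH^q(\IO^p_X)_x .
\]
By (H1), $A^{p,q}=0$ for $p+q>2n$. The cases $p+q<2n$ and $p+q=2n$ need different arguments.

\subsubsection{Total degree less than $2n$}

\begin{lem}\label{low}
If $q>p$ and $p+q<2n$, then $A^{p,q}=0$.
\end{lem}

\begin{proof}
We may assume $p\ge0$. The inequalities give $p<n$. Let $A$ and $B$ be the stalks at $x$ of $\IO^p_X$ and $\IO^{2n-p}_X$, viewed as complexes of $R$-modules. Complete $L_{n-p}$ to a triangle
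\[
A\longrightarrow B\longrightarrow K\xrightarrow{\ [1]\ }.
\]
By Lemma \ref{rigid}, applied to $X-\{x\}$, the morphism $L_{n-p}$ is an isomorphism away from $x$. So $K$ has cohomology of finite length, and $R\Gamma_\m K\to K$ is an isomorphism. We obtain a commutative diagram whose bottom row is exact:
\[
\begin{array}{ccccc}
H^{q-1}_\m(K)&\longrightarrow&H^q_\m(A)&&\\
\downarrow{\scriptstyle\simeq}&&\downarrow&&\\
H^{q-1}(K)&\xrightarrow{\ \delta\ }&H^q(A)&\longrightarrow&H^q(B).
\end{array}
\]
Since $q>p$, we have $(2n-p)+q>2n$, and so $H^q(B)=0$ by (H1). Thus $\delta$ is surjective.

By local duality and (H2), $H^q_\m(A)$ is the Matlis dual of $A^{2n-p,\,2n-q}$. The latter vanishes by (H1), because $4n-p-q>2n$. Thus $\delta$ is also zero, and $H^q(A)=0$.
\end{proof}

\subsubsection{The crucial degree $p+q=2n$}
In this degree the local cohomology group above has no reason to vanish. We use instead the support condition of the topological intersection complex.

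\begin{lem}\label{mid}
If $p\le n$, then $A^{p,2n-p}=0$.
\end{lem}

\begin{proof}
The filtration $F$ on the stalk of $\IO^\bullet_X$ is exhaustive and vanishes in large degrees. Its graded pieces are acyclic outside $[0,2n]$. There is therefore a convergent spectral sequence
\begin{equation}\label{ss}
E_1^{a,b}=A^{a,b}\ \Longrightarrow\ \HH^{a+b}(IC_X)_x\otimes\C .
\end{equation}

The differentials leaving $E_r^{p,2n-p}$ land in total degree $2n+1$, so they vanish by (H1).

The differentials arriving at $E_r^{p,2n-p}$ start from $E_r^{a,b}$ with $a=p-r\le n-1$ and $b=2n-1-a\ge n$. These terms vanish by Lemma \ref{low}.

Hence $A^{p,2n-p}=E_\infty^{p,2n-p}$ is a subquotient of $\HH^{2n}(IC_X)_x\otimes\C$. This group is zero, since the intersection complex of a space of dimension $2n>0$ has no cohomology sheaves in degrees $\ge 2n$.
\end{proof}

\subsubsection{End of the proof}
Suppose that $A^{p,q}\ne0$. Then $p+q\le2n$.

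If $p<n$, Lemmas \ref{low} and \ref{mid} give $q\le p<n$. If $p=n$, Lemma \ref{mid} gives $q<n$. If $p>n$, then $q\le 2n-p<n$.

In all cases $q\le p$ and $q<n$. This proves Theorem \ref{step}. \qed

\subsection{Proof of Corollary \ref{van}}

We prove i) by induction on $n$, the case $n=0$ being clear. By Proposition \ref{red} below, there is a closed discrete subset $Z\subset X$ such that, near each point of $X-Z$, the space $X$ is the product of an open subset of $\C^2$ and a symplectic variety of dimension $2n-2$.

By (H4), conditions \eqref{A} and \eqref{B} pass from a variety to its product with a manifold. So they hold on $X-Z$.

Apply Theorem \ref{step} to a small neighbourhood of a point $x\in Z$. It gives \eqref{A} at $x$. It also shows that $x$ can lie in the support of $\HH^q(\IO^p_X)$ only if $2q+2\le 2n$. As $x$ has codimension $2n$, condition \eqref{B} holds on all of $X$.

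Assertion ii) follows from i), the construction \eqref{Lk}, and Lemma \ref{rigid}. \qed

\subsection{Proof of the purity theorem \ref{pure}}

Fix $k$ and put $p=\lceil k/2\rceil$. For $a<p$ we have $k-a>a$, so $\HH^{k-a}(\IO^a_X)=0$ by \eqref{A}. It follows that $\HH^k(\IO^\bullet_X/F^p)=0$. Hence the map
\[
\HH^k(F^p\IO^\bullet_X)_x\longrightarrow\HH^k(IC_X)_x\otimes\C
\]
is surjective.

Let $N\subset H^k(E,\Q)$ be the image of $\HH^k(IC_X)_x$ under $\iota$. Since $\iota$ is filtered, $N$ is contained in the image of $(R^k\pi_*\Omega_Y^{\ge p})_x$.

Deligne's Hodge filtration on $H^k(E,\C)$ is defined by the filtration by degree on the holomorphic forms of the closed strata of $E$ \cite{De}. Restriction of forms from $Y$ to these strata preserves the degree. We conclude that
\[
N\subset H^k(E,\Q)\cap F^p .
\]

Since $E$ is projective, the weights of $H^k(E,\Q)$ are at most $k$. Take $0\neq v\in N$, and let $w\le k$ be the least integer with $v\in W_w$. The image of $v$ in $\Gr^W_w$ is nonzero and lies in $F^p\cap\overline{F^p}$. Therefore $w\ge2p\ge k$.

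This is impossible for $k$ odd, so $N=0$ in that case. For $k=2p$, every element of $N$ is a rational class in $W_{2p}\cap F^p$, and so defines a morphism $\Q(-p)\to H^{2p}(E,\Q)$. The theorem follows. \qed

\begin{rem}
The bounds \eqref{A} and \eqref{B} are sharp. Let $x$ be the vertex of the closure of the minimal nilpotent orbit of $\mathfrak{sl}_{n+1}$, which is resolved by $T^*\mathbb P^n$. Then $\HH^{2q}(IC_X)_x=\Q(-q)$ for $0\le q<n$. These classes do not lie in $F^{q+1}$, so the proof above shows that $\HH^q(\IO^q_X)_x\ne0$.
\end{rem}

\section{Reduction to an isolated point}

Since $X$ is normal, the Poisson bracket defined by $\sigma$ on $X_\reg$ extends to $\OO_X$. Write $H_g=\{g,\cdot\}$ for the Hamiltonian vector field of a local holomorphic function $g$. Let $Z\subset X$ be the closed analytic subset on which all brackets $\{g,g'\}$ vanish.

The next proposition is the analytic form of part of Kaledin's structure theorem \cite{Ka}. We include a proof because the induction passes through germs which are not given algebraically.

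\begin{prop}\label{red}
Let $X$ be a symplectic variety of dimension $2n>0$.

i) If $x\notin Z$, then $(X,x)\simeq(\C^2,0)\times(S,s)$, where $S$ is a symplectic variety of dimension $2n-2$.

ii) The set $Z$ is discrete.
\end{prop}

\subsection{Splitting off a plane}
This is the usual Darboux--Weinstein argument. Recall that a holomorphic vector field on a complex space has a local flow. If the field does not vanish at $x$, the flow identifies the germ with a product $(\C,0)\times(X',x)$, and the field with $\partial/\partial t$ \cite[\S2.11--2.12]{Fi}.

Choose $u\in\m_x$ such that $H_u$ does not vanish at $x$. By the above there is $t\in\m_x$ with $\{u,t\}=1$. The fields $H_u$ and $H_t$ commute. Their flows identify $(X,x)$ with $(\C^2,0)\times(S,s)$, where $S=\{u=t=0\}$.

The functions pulled back from $S$ are those which commute with $u$ and $t$. By the Jacobi identity they are closed under the bracket, so the product is a product of Poisson spaces. The factor $S$ is normal with rational singularities, because $X$ is. Its bracket is nondegenerate on $S_\reg$, because $X_\reg=\C^2\times S_\reg$. This proves i).

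\subsection{The points of rank zero}
We use the pull-back theorem of Kebekus and Schnell \cite[\S14]{KS}. Reflexive differential forms can be pulled back along any holomorphic map between complex spaces with rational singularities. This operation is compatible with composition, and it agrees with the usual pull-back on K\"ahler forms.

Suppose that $Z$ contains a locally closed submanifold $Z_0$ of positive dimension. After shrinking $X$, choose a function $g$ such that $d(g|_{Z_0})$ vanishes nowhere.

Let $\pi:Y\to X$ be a resolution which is functorial for local isomorphisms \cite{Wl}. The flow of $H_g$ lifts to $Y$, and so defines a vector field $\tilde H$. The identity
\begin{equation}\label{ham}
i_{\tilde H}\tilde\sigma=\pm\,\pi^*dg
\end{equation}
holds over $X_\reg$, hence on all of $Y$.

The flow of $H_g$ fixes $Z$ pointwise. Therefore the flow of $\tilde H$ preserves each fibre of $\pi$ over $Z_0$. Choose a nonempty smooth open subset $E_0$ of the reduced space $\pi^{-1}(Z_0)$ on which $\pi_0=\pi|_{E_0}:E_0\to Z_0$ is a submersion. Then $\tilde H$ is tangent to $E_0$ and to the fibres of $\pi_0$.

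Let $\tau$ be the pull-back of $\sigma$ to $Z_0$. By compatibility with composition, $\tilde\sigma|_{E_0}=\pi_0^*\tau$. So the left side of \eqref{ham} restricts to zero on $E_0$. The right side restricts to $\pm\pi_0^*d(g|_{Z_0})$, which is nonzero. This contradiction proves ii). \qed

\section{Mixed Hodge structures on links}

In this section $X$ and $\sigma$ are algebraic. We use the following results of Kaledin \cite{Ka}. The variety $X$ is the union of finitely many symplectic leaves. They are smooth, locally closed and of even dimension, and the closure of a leaf is a union of leaves. The normalization of the closure of each leaf is a symplectic variety.

By iterating Proposition \ref{red} i), we see that $X$, with its partition into leaves, is locally a product along each leaf.

\subsection{Coefficients with finite monodromy}

We regard a $\Q$-local system with finite monodromy as a variation of Hodge structure of type $(0,0)$.

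\begin{lem}\label{coef}
Let $\LL$ be a $\Q$-local system with finite monodromy on a leaf $S$, and let $T$ be any leaf. The restriction of $\HH^k(IC_{\overline S}(\LL))$ to $T$ is zero for $k$ odd. For $k=2p$ it has the form $\LL'(-p)$, where $\LL'$ is a local system with finite monodromy.
\end{lem}

\begin{proof}
Let $\hat S$ be the normalization of $\overline S$. Let $S'$ be the normalization of $\hat S$ in a finite \'etale cover of $S$ which trivializes $\LL$.

The complement of $S$ in $\hat S$ has codimension at least $2$, so $S'\to\hat S$ is \'etale in codimension one. Hence $S'$ is log terminal, and in particular has rational singularities \cite[5.20, 5.22]{KM}. The pull-back of the symplectic form extends to a symplectic form on $S'_\reg$. So $S'$ is a symplectic variety.

Let $f:S'\to\overline S$ be the finite map. Then $IC_{\overline S}(\LL)$ is a direct summand of a sum of copies of $f_*IC_{S'}$, as a Hodge module. By Theorem \ref{pure}, its stalks vanish in odd degree and are pure of type $(p,p)$ in degree $2p$.

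The local product structure shows that the cohomology sheaves are locally constant on $T$. So $\HH^{2p}(IC_{\overline S}(\LL))|_T$ is a polarizable variation of type $(p,p)$, and its monodromy preserves a definite form.

This sheaf is also a summand of a sum of copies of $R^{2p}g_*\Q|_T$, where $g$ is the composite of $f$ with a resolution of $S'$. The sheaf $R^{2p}g_*\Z$ is locally constant on a dense Zariski open subset of $T$, whose fundamental group surjects onto that of $T$. So the monodromy also preserves a lattice, and it is therefore finite.
\end{proof}

\subsection{Duality}

Let $\TT$ be the full subcategory of $D^bMHM(X)$ formed by the objects $M$ with the following property. For each leaf $i_S:S\to X$, the cohomology objects of $i_S^*M$ are variations of mixed Hodge structure whose weight graded pieces are Tate twists of local systems with finite monodromy. This is a triangulated subcategory, and it contains $\Q_X$.

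\begin{prop}\label{cat}
The category $\TT$ is stable under Verdier duality. If $j$ is the inclusion of a locally closed union of leaves, then $\TT$ is stable under $j_!j^*$, $j_*j^!$ and $j_*j^*$.
\end{prop}

\begin{proof}
Stability under $j_!j^*$ is clear from the definition. The localization triangles and the weight filtration then show that $\TT$ is generated by the objects $i_{S!}\LL(r)$, where $\LL$ has finite monodromy.

By Lemma \ref{coef}, $IC_{\overline S}(\LL)$ belongs to $\TT$. So the cone of $i_{S!}\LL\to IC_{\overline S}(\LL)$ belongs to $\TT$, and it is supported on leaves of smaller dimension. By induction on the dimension of the support, $\TT$ is generated by the objects $IC_{\overline S}(\LL)(r)$.

Up to shift, this family is stable under duality. Hence $\TT$ is stable under duality, and therefore under $j_*j^!$. Finally, $j_*j^*=(j_*j^!)(j_!j^*)$.
\end{proof}

\subsection{Proof of Corollary \ref{link}}

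Objects of $\TT$ have mixed Tate stalks. The local cohomology $H^*_{\{x\}}(X,\Q)$ is dual to the stalk at $x$ of the Verdier dual of $\Q_X$. It is mixed Tate by Proposition \ref{cat}. The reduced cohomology of the link in degree $k$ is $H^{k+1}_{\{x\}}(X,\Q)$, which proves i).

For ii), let $j:S\to X$ be a leaf. It is stable under the $\C^*$-action. Since the action is contracting, the restriction from $H^*(S,\Q)$ to the stalk of $j_*\Q_S$ at the vertex is an isomorphism. This stalk is mixed Tate, again by Proposition \ref{cat}. \qed

\section{Intersection cohomology of compact symplectic varieties}

\subsection{Symplectic hard Lefschetz}

Let $X$ be a compact K\"ahler symplectic variety. A projective resolution $Y$ of $X$ is a compact K\"ahler manifold. By (H3), $IH^*(X,\Q)$ is a direct summand of $H^*(Y,\Q)$ as a Hodge structure, and
\[
IH^{p,q}(X)=\mathbb H^q(X,\IO^p_X);
\]
see also \cite{S3}. Taking hypercohomology in Corollary \ref{van} ii) proves Theorem \ref{llv} i).

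From now on $X$ is primitive. The space $V=H^2(X,\Q)$ is a Hodge substructure of $H^2(Y,\Q)$, and $V^{2,0}$ is spanned by the class of $\tilde\sigma$ \cite{BL}. We denote this class by $\sigma$ and normalize it by $(\sigma,\bar\sigma)=1$.

Cup product with a class from $X$ commutes with $\iota$ and $\rho$. So the map induced by \eqref{Lk} is $e_\sigma^k$.

\subsection{Two commuting triples}

Let $h_1$ and $h_2$ act on $IH^{p,q}$ by $p-n$ and $q-n$. Put $e_1=e_\sigma$ and $e_2=e_{\bar\sigma}$. By i) and complex conjugation there are $\mathfrak{sl}_2$-triples $(e_i,h_i,f_i)$, with $f_1$ of bidegree $(-2,0)$ and $f_2$ of bidegree $(0,-2)$.

In a finite dimensional representation of $\mathfrak{sl}_2$, a vector of weight zero which is killed by the raising operator is invariant. Since $e_2$ commutes with $e_1$ and $h_1$, it commutes with $f_1$. Then $f_1$ commutes with $e_2$ and $h_2$, hence with $f_2$. By symmetry, the two triples commute.

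Let $a=\alpha\sigma+\beta\bar\sigma$ with $\alpha\beta\ne0$. Since $h=h_1+h_2$, the pair $(e_a,h)$ extends to a triple, with $\Lambda_a=\alpha^{-1}f_1+\beta^{-1}f_2$. As $(a,a)=2\alpha\beta$, we obtain
\begin{equation}\label{F}
F_a:=\tfrac12(a,a)\Lambda_a=\beta f_1+\alpha f_2 .
\end{equation}
Thus $F_a$ depends linearly on $a$ in the plane $P=\langle\sigma,\bar\sigma\rangle$. For $a,b\in P$ we have
\begin{equation}\label{rel}
\begin{gathered}
{}[F_a,F_b]=0,\qquad [e_a,F_a]=\tfrac12(a,a)h,\\
[[e_a,F_b],e_a]=2(a,b)e_a-(a,a)e_b,\\
[[F_a,e_b],F_a]=2(a,b)F_a-(a,a)F_b .
\end{gathered}
\end{equation}
Indeed, if $b=\gamma\sigma+\delta\bar\sigma$, both sides of the second line equal $2\alpha^2\delta\, e_1+2\beta^2\gamma\, e_2$. Both sides of the third line equal $2\beta^2\gamma\, f_1+2\alpha^2\delta\, f_2$.

\subsection{Deformation of the plane}

We use the following results of Bakker and Lehn \cite[\S4--5]{BL}. Small locally trivial deformations of $X$ are primitive symplectic varieties. Their periods fill a neighbourhood of $[\sigma]$ in the quadric $(a,a)=0$ of $\mathbb P(V_\C)$. Moreover $\int_Xa^{2n}$ is a nonzero multiple of $(a,a)^n$.

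Locally trivial deformations are topologically trivial \cite[Proposition 5.1]{AV}. They therefore preserve the graded space $IH^*(X,\Q)$ and the operators $e_a$.

The previous subsection thus applies to the complexification of every plane in a nonempty open subset of the real Grassmannian of $2$-planes in $V_\R$. The pairs $(a,b)$ which span such a complex plane are Zariski dense in $V_\C\times V_\C$.

The classes $a$ for which $\Lambda_a$ exists form a Zariski open subset of $V_\C$. On this subset, $a\mapsto F_a=\frac12(a,a)\Lambda_a$ is a rational map defined over $\Q$. By \eqref{F} and density, it satisfies $F_{a+b}=F_a+F_b$. So it extends to a linear map on $V$. By density again, the relations \eqref{rel} hold for all $a,b\in V$.

\subsection{Proof of Theorem \ref{llv} ii) and iii)}

Put $R_{a,b}=[e_a,F_b]-\frac12(a,b)h$. By \eqref{rel}, this expression is alternating in $a$ and $b$.

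The expressions $[[e_a,F_b],e_c]$ and $[[F_a,e_b],F_c]$ are symmetric in $a$ and $c$, because the $e$'s commute with each other and so do the $F$'s. Polarizing the last two lines of \eqref{rel} therefore gives
\[
[R_{a,b},e_c]=e_{r_{a,b}(c)},\qquad [R_{a,b},F_c]=F_{r_{a,b}(c)},
\]
where $r_{a,b}(c)=(b,c)a-(a,c)b$. By the Jacobi identity, $r_{a,b}\mapsto R_{a,b}$ is a representation of $\so(V)\simeq\bigwedge^2V$.

These are exactly the brackets of
\[
\so(V\oplus U)=V\oplus(\so(V)\oplus\Q h)\oplus V .
\]
To see this, take an isotropic basis $u_\pm$ of $U$ with $(u_-,u_+)=-1$. Let $h$ act by $\pm2$ on $u_\pm$ and by $0$ on $V$. For $v\in V$, set
\[
e_a(u_-)=F_a(u_+)=a,\qquad e_a(v)=(a,v)u_+,\qquad F_a(v)=(a,v)u_-,
\]
and $e_a(u_+)=F_a(u_-)=0$. These operators satisfy the same relations.

We obtain a nonzero representation of $\so(V\oplus U)$ on $IH^*(X,\Q)$. It is faithful, because $\dim(V\oplus U)\ge5$ and the Lie algebra is simple.

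If $(a,a)\ne0$, then $\Lambda_a=2F_a/(a,a)$. If $(a,a)=0$, then $e_a^{2n}=0$ and $\Lambda_a$ does not exist. So the image of the representation is $\mathfrak g(X)$. This proves ii).

For iii), choose a positive definite $3$-space in $V_\R$ containing $\mathrm{Re}\,\sigma$ and $\mathrm{Im}\,\sigma$. Its orthogonal Lie algebra $\mathfrak{su}(2)$ acts on $IH^k(X,\R)$. The standard Cartan element $2R_{\sigma,\bar\sigma}=h_1-h_2$ acts on $IH^{p,q}$ by $p-q$, which is odd when $k$ is odd. Every irreducible real representation of $\mathfrak{su}(2)$ with odd weights is quaternionic, so its dimension is divisible by $4$. \qed

\begin{thebibliography}{99}

\bibitem{AV} E. Amerik and M. Verbitsky, \emph{Contraction centers in families of hyperk\"ahler manifolds}, Selecta Math. 27 (2021).

\bibitem{AB} D. Arinkin and R. Bezrukavnikov, \emph{Perverse coherent sheaves}, Mosc. Math. J. 10 (2010), 3--29.

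\bibitem{BL} B. Bakker and C. Lehn, \emph{The global moduli theory of symplectic varieties}, J. reine angew. Math. 790 (2022), 223--265.

\bibitem{Be} A. Beauville, \emph{Symplectic singularities}, Invent. Math. 139 (2000), 541--549.

\bibitem{De} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974), 5--77.

\bibitem{Fi} G. Fischer, \emph{Complex analytic geometry}, Lecture Notes in Math. 538, Springer, 1976.

\bibitem{Ka} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. reine angew. Math. 600 (2006), 135--156.

\bibitem{KS} S. Kebekus and C. Schnell, \emph{Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. 34 (2021), 315--368.

\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{LL} E. Looijenga and V. Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997), 361--412.

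\bibitem{Lu} G. Lusztig, \emph{Character sheaves V}, Adv. Math. 61 (1986), 103--155.

\bibitem{Na} Y. Namikawa, \emph{Extension of $2$-forms and symplectic varieties}, J. reine angew. Math. 539 (2001), 123--147.

\bibitem{PW} N. Proudfoot and B. Webster, \emph{Intersection cohomology of hypertoric varieties}, J. Algebraic Geom. 16 (2007), 39--63.

\bibitem{S1} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988), 849--995.

\bibitem{S2} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990), 221--333.

\bibitem{S3} M. Saito, \emph{Decomposition theorem for proper K\"ahler morphisms}, Tohoku Math. J. 42 (1990), 127--147.

\bibitem{vSS} D. van Straten and J. Steenbrink, \emph{Extendability of holomorphic differential forms near isolated hypersurface singularities}, Abh. Math. Sem. Univ. Hamburg 55 (1985), 97--110.

\bibitem{Ti} B. Tighe, \emph{The LLV algebra for primitive symplectic varieties with isolated singularities}, arXiv:2211.06776.

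\bibitem{Ve} M. Verbitsky, \emph{Cohomology of compact hyperk\"ahler manifolds and its applications}, Geom. Funct. Anal. 6 (1996), 601--611.

\bibitem{Wl} J. W{\l}odarczyk, \emph{Resolution of singularities of analytic spaces}, Proceedings of the G\"okova Geometry-Topology Conference 2008, 31--63.

\end{thebibliography}

\end{document}
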